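\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\vep}{\varepsilon}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{\bf Remark}
\numberwithin{equation}{section}

\title{Exact tail asymptotics for the edge eigenvalues of $\beta$-ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine both tails of the $k$-th largest eigenvalue of the Hermite and Laguerre $\beta$-ensembles up to a factor $1+o(1)$, for every $\beta>0$ and every fixed $k\ge1$, uniformly in the Laguerre parameter. The right tail formula holds for all deviations beyond the Tracy-Widom scale, and the left tail formula holds throughout the moderate deviation range. In particular the exponential constants are $2\beta k/3$ and $\beta/24$ for all $\beta$ and $k$. In the limit we obtain both tails of $TW_\beta^{(k)}$, with their polynomial prefactors and multiplicative constants. This proves the predictions of Borot-Nadal and of Borot-Eynard-Majumdar-Nadal through the constant term, and the soft edge prediction of Forrester-Witte. The proofs use loop equations with a hard wall, the FKG inequality and Selberg's integral.
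\end{abstract}
\maketitle

\section{Introduction and statements of main results}

The Hermite and Laguerre $\beta$-ensembles extend the eigenvalue laws of Gaussian and Wishart matrices ($\beta=1,2,4$) to all $\beta>0$. Ram\'irez, Rider and Vir\'ag \cite{RRV} proved that their $k$-th largest eigenvalue has a scaling limit $TW_\beta^{(k)}$. For $k=1$ they also found the leading terms $-\frac23\beta t^{3/2}$ and $-\frac1{24}\beta t^3$ of the logarithms of the right and left tails. Dumaz and Vir\'ag \cite{DV13} refined the right tail to $t^{-3\beta/4+o(1)}e^{-2\beta t^{3/2}/3}$.

Asymptotics up to a factor $1+o(1)$ are known for $\beta=1,2,4$ by integrable methods \cite{TW94,DIK08,BBD08}. For general $\beta$ and $k=1$ they were predicted by Borot and Nadal \cite{BN12} for the right tail (see also \cite{F12}), and by Borot, Eynard, Majumdar and Nadal \cite{BEMN11} for the left tail. Those derivations assume that expansions at a macroscopic distance from the edge, of the kind justified in \cite{BG13}, remain valid down to the Tracy-Widom scale. For general $k$, Forrester and Witte \cite{FW12} predicted the left tail through the logarithmic term. See \cite{F14} for a survey of these conjectures.

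For finite $n$ and general $\beta$, the known moderate deviation results concern the logarithm of the probability. Ledoux and Rider \cite{LR10} obtained the exponents $3/2$ and $3$ for the largest eigenvalue, and Baslingker, Basu, Bhattacharjee and Krishnapur \cite{BBBK25} obtained the optimal constants. Their right tail upper bounds require $\beta\ge1$; the Hermite case with $\beta<1$ is treated by Bao and Xu \cite[Proposition A.1]{BX26}. Their left tail upper and lower bounds require $t\le n^{1/6-\vep}$ and $t\le n^{1/9-\vep}$ respectively. Precise results for $\beta=2$ can be found in \cite{EKS16,Liu26}, and lower tail large deviations in \cite{WZ26}.

The closest work to ours is that of Baslingker \cite{Bas26} on $k\ge2$. It proves the right tail constant $2\beta k/3$ as a lower bound for all $\beta$, and as an upper bound for $\beta\in\{1\}\cup[2,\infty)$ (for $\beta\ge2/k$ in the limit). It also proves the sharp left tail upper bound in the limit, and for finite $n$ when $\beta=1$, $k=2$ and $t\le n^{1/6-\vep}$. The other values of $\beta$ and $k$ are left open there.

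In this paper we remove these restrictions and find the asymptotics of the probabilities themselves.

\subsection{Deviations in Hermite and Laguerre $\beta$-ensembles}
Throughout,
\[
\alpha=\beta/2,\qquad \kappa=1-1/\alpha,\qquad \nu=\alpha+1/\alpha-3=\alpha\kappa^2-1,\qquad \Delta(\lambda)=\prod_{i<l}(\lambda_i-\lambda_l).
\]
The Hermite and Laguerre ensembles are the laws of $\lambda_1>\dots>\lambda_n$ with densities proportional to
\[
\Delta(\lambda)^\beta\prod_i e^{-\beta\lambda_i^2/4}\qquad\text{and}\qquad
\Delta(\lambda)^\beta\prod_i\lambda_i^{\alpha(m-n+1)-1}e^{-\alpha\lambda_i}\mathbf 1_{\lambda_i>0},
\]
where $m>n-1$ is real. To treat them together, set
\[
\theta=0,\quad u_i=\frac{\lambda_i}{\sqrt n}\quad\text{(Hermite)};\qquad
\theta=\sqrt{\frac nm},\quad u_i=\frac{\lambda_i-m-n}{\sqrt{mn}}\quad\text{(Laguerre)},
\]
and let $\sigma(z)=1+\theta^2+\theta z$. By \cite{RRV}, in the Hermite case and along every sequence $m=m(n)>n-1$,
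\begin{equation}\label{eq:RRV}
X_{n,k}:=(n/\sigma(2))^{2/3}(u_k-2)\implies TW_\beta^{(k)}.
\end{equation}
The constants $n_0,t_0$ below, and those implied by $O(\cdot)$, depend only on $\beta$ and $k$. In particular they do not depend on $m$.

For the right tail define
\[
J(s)=\int_2^s\frac{\sqrt{z^2-4}}{2\sigma(z)}\,dz,\qquad
C^+_{\beta,k}=(2\pi)^{-k}\prod_{i=1}^k\Gamma(i\alpha)\,\Gamma(1+(i-1)\alpha).
\]

\begin{theorem}\label{t:right}
Fix $\beta>0$ and $k\ge1$. Let $s>2$ and $t=(n/\sigma(2))^{2/3}(s-2)$. In both ensembles, for all $n\ge n_0$ and all $t\ge t_0$,
\[
\P(u_k\ge s)=C^+_{\beta,k}\Big(\frac{s+\sqrt{s^2-4}}2\Big)^{(\alpha-1)k}
\Big(\frac{\alpha n(s^2-4)^{3/2}}{\sigma(s)}\Big)^{-\alpha k^2}e^{-\beta knJ(s)}\big(1+O(t^{-3/2}+n^{-1})\big).
\]
\end{theorem}

For the left tail let $-2<x<2$ and
\begin{equation}\label{eq:f}
f(z)=\frac{(z-x)(4-z^2)}{\sigma(z)},\qquad A=\max_{x\le z\le2}f(z).
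\end{equation}
The maximum is attained at a unique point $z_0$ (see Section \ref{s:det}). Put $r_0=z_0-x$ and $\Sigma_0=\sqrt{r_0(3z_0-x)}$. Viewing $A,r_0,\Sigma_0$ as functions of $x$, define
\[
\Phi(x)=\int_x^2\frac{A}{8\sigma},\qquad \Psi(x)=\int_x^2\frac{\Sigma_0}{2\sigma},\qquad \Xi(x)=\int_x^2\frac{r_0}{2\sigma}.
\]
Let $\eta(z)=\log\Gamma(1+z)-(z+\frac12)\log z+z-\frac12\log2\pi-\frac1{12z}$, which is $O(z^{-3})$, and let $\gamma_E$ be Euler's constant. Set
\begin{gather*}
\chi=\alpha\Big(\frac1{12}-\zeta'(-1)\Big)+\frac{\gamma_E}{12\alpha}-\frac14\log(2\pi\alpha^2)+\sum_{i\ge1}\eta(i\alpha),\qquad
\tau_\beta=2^{-1-25\nu/24}e^{\chi},\\
g_k=(k-1)(\alpha k-1),\qquad
C^-_{\beta,k}=\tau_\beta\,(2\pi)^{-(k-1)/2}\,(2^{5/2}\beta)^{-g_k/2}\prod_{i=1}^{k-1}\Gamma(i\alpha).
\end{gather*}

\begin{theorem}\label{t:left}
Fix $\beta>0$ and $k\ge1$. Let $-1\le x<2$ and $t=(n/\sigma(2))^{2/3}(2-x)$. In both ensembles, for all $n\ge n_0$ and $t\ge t_0$,
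\begin{multline*}
\P(u_k\le x)=C^-_{\beta,k}\,t^{\nu/8-3g_k/4}
\exp\Big(-\beta n^2\Phi(x)+(\beta k-\alpha-1)n\Psi(x)-(\alpha-1)n\Xi(x)\Big)\\
\times\exp\Big(O\big(t^{-3/2}+\sqrt{2-x}+\vep_n\big)\Big),
\end{multline*}
where $\vep_n\to0$ is a sequence depending only on $\beta$ and $k$.
\end{theorem}

The last factor tends to $1$ whenever $1\ll t\ll n^{2/3}$, and stays bounded above and below when $t$ is of order $n^{2/3}$. Keeping only the leading exponents settles the cases left open in \cite{BBBK25,Bas26}.

\begin{theorem}\label{t:mod}
For all $\beta>0$, $k\ge1$ and $\vep>0$ there are $n_1,t_1,\gamma>0$ such that, in both ensembles and for every $m>n-1$, if $n\ge n_1$ and $t_1\le t\le\gamma n^{2/3}$ then
\[
\Big|\log\P(X_{n,k}\ge t)+\frac{2\beta k}3t^{3/2}\Big|\le\vep t^{3/2},\qquad
\Big|\log\P(X_{n,k}\le-t)+\frac\beta{24}t^3\Big|\le\vep t^3.
\]
\end{theorem}

Letting $n\to\infty$ instead gives the tails of the limiting laws.

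\begin{theorem}\label{t:TW}
For all $\beta>0$ and $k\ge1$, as $t\to\infty$,
\begin{align*}
\P\big(TW_\beta^{(k)}>t\big)&=C^+_{\beta,k}\,(4\beta t^{3/2})^{-\beta k^2/2}\exp\Big(-\frac{2\beta k}3t^{3/2}\Big)\big(1+O(t^{-3/2})\big),\\
\P\big(TW_\beta^{(k)}<-t\big)&=C^-_{\beta,k}\,t^{\nu/8-3g_k/4}\exp\Big(-\frac\beta{24}t^3+\frac{\sqrt2}3\Big(\beta k-\frac\beta2-1\Big)t^{3/2}\Big)\big(1+O(t^{-3/2})\big).
\end{align*}
\end{theorem}

\begin{remark}
For $k=1$ these are the formulas predicted in \cite{BN12,BEMN11}. For instance, $\beta=2$ gives $\chi=\zeta'(-1)$ and the known constant $\tau_2=2^{1/24}e^{\zeta'(-1)}$ of \cite{DIK08}. The papers \cite{BN12,BEMN11} also predict the further terms of the expansions in powers of $t^{-3/2}$, which we do not treat. We obtain no rate for $\vep_n$, which enters only through \eqref{eq:RRV}.
\end{remark}

\subsection{Selberg integrals and the FKG inequality}
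Apart from \eqref{eq:RRV}, we use two classical results. The first is Selberg's integral and its limits \cite[Chapter 4]{F10}. For $c>0$, integrating over $v_1>\dots>v_N$ in $\R$, $(0,\infty)$ and $(0,1)$ respectively,
\begin{align}
\int\Delta(v)^\beta\prod_ie^{-v_i^2/2}\,dv&=(2\pi)^{N/2}\prod_{i=1}^N\frac{\Gamma(i\alpha)}{\Gamma(\alpha)},\label{eq:Mehta}\\
\int\Delta(v)^\beta\prod_iv_i^{c-1}e^{-v_i}\,dv&=\prod_{i=1}^N\frac{\Gamma(i\alpha)\Gamma(c+(i-1)\alpha)}{\Gamma(\alpha)},\label{eq:Lag}\\
\int\Delta(v)^\beta\prod_iv_i^{c-1}\,dv&=\prod_{i=1}^N\frac{\Gamma(i\alpha)\Gamma(c+(i-1)\alpha)}{\Gamma(\alpha)}\cdot\frac{\Gamma(1+(i-1)\alpha)}{\Gamma(c+1+(N+i-2)\alpha)}.\label{eq:Sel}
\end{align}
The second is the FKG inequality in the form of \cite{KR80}. If a probability density $\mu$ on $\R^N$ satisfies $\mu(u\vee v)\mu(u\wedge v)\ge\mu(u)\mu(v)$, then any two square integrable, coordinatewise nonincreasing functions are nonnegatively correlated. Every density of the form $\prod_{i<l}(u_i-u_l)_+^\beta\prod_iw(u_i)$ satisfies the hypothesis, because $v\mapsto v_+^\beta$ is log-concave.

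\subsection{Outline of the proofs}
We place a hard wall at $x$ and fix $k$ points $y_l$ to its right. The main step is an optimal bound on the Stieltjes transform of the remaining points, valid down to the Tracy-Widom scale (Proposition \ref{p:local}). It comes from loop equations \cite{J98,BG13}. The idea of testing them against powers of the quantity to be estimated is due to Bourgade, Mody and Pain \cite{BMP22}, who work without a wall. The wall introduces an unknown random constant into the equation. We locate it using the fact that a suitable version of the Stieltjes transform is monotone on $(x,\infty)$.

\subsubsection{\textbf{Right tails.}}
As in \cite{BN12,F12}, the density of the top points is a moment of the characteristic polynomial of the others. We compute such moments in the presence of a wall. The FKG inequality then shows that a wall slightly to the right of the edge has a negligible effect.

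\subsubsection{\textbf{Left tails.}}
The loop equations give three terms of $\partial_x\log\P(u_1\le x)$ with an integrable error. Following the strategy of \cite{DIK08,BEMN11}, we find the constant of integration by moving the wall until a Selberg integral appears. The points allowed to the right of the wall gather near $z_0$ and contribute a Gaussian integral.

\subsection*{Organization of this paper}
Section \ref{s:wall} proves the bound on the Stieltjes transform, and Section \ref{s:mom} computes the moments. Theorem \ref{t:right} is proved in Section \ref{s:right}. Theorems \ref{t:left}, \ref{t:mod} and \ref{t:TW} are proved in Section \ref{s:left}.

\section{Ensembles with a hard wall}\label{s:wall}

Let $j,k\ge0$ be bounded integers and $N=n-j$. Constants $c,C>0$ depend only on $\beta$ and the bound on $j,k$. We take $n$ large, so that $0\le\theta\le2$. Since $\sigma(z)=(1-\theta)^2+\theta(z+2)$, we have $\sigma>0$ and $\theta/\sigma(z)\le1/(z+2)$ on $(-2,\infty)$. We write $F[z,y]=(F(z)-F(y))/(z-y)$, with $F[z,z]=F'(z)$, and $\omega(r)=\sqrt{r(1+r)}$.

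In the variables $u_i$, both ensembles have density proportional to $\Delta(u)^\beta\prod w(u_i)$, where $w=e^{-\alpha nu^2/2}$ or $w=\sigma^{\alpha(m-n+1)-1}e^{-\alpha m\sigma}\mathbf 1_{\sigma>0}$. In both cases
\begin{equation}\label{eq:Pearson}
\sigma(u)\,w'(u)/w(u)=-\alpha n(u+2\theta)+(\alpha-1)\theta .
\end{equation}
Let $\P_N$ be the law of $N$ ordered points with this weight, and $Z_N$ its normalizing constant. Thus $\P=\P_n$. The law $\P_N$ is the Hermite ensemble of size $N$ or the Laguerre ensemble with parameters $(N,m-j)$, with centring and scale changed by $O(1/n)$. So \eqref{eq:RRV} also holds under $\P_N$.

For $-2<x\le3$ and $y\in(x,\infty)^k$, put $\Pi_y=\prod_{l\le k}\prod_{i\le N}(y_l-u_i)^\beta$ and
\[
\E^{x,y}F=\frac{\E_N[F\,\Pi_y;\,u_1\le x]}{\E_N[\Pi_y;\,u_1\le x]},\qquad p(x,y)=\partial_x\log\E_N[\Pi_y;\,u_1\le x].
\]
When $k=0$ we write $p_N(x)=\partial_x\log\P_N(u_1\le x)$. From now on $\E$ and the $L^q$ norms $\|\cdot\|_q$ refer to $\E^{x,y}$.

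\subsection{Loop equations}
For $\re z>x$ define $W(z)=\sum_i(z-u_i)^{-1}$ and
\begin{gather}
Y(z)=z+2\theta-\frac2n\sigma(z)W(z)=z+\frac{2\theta j}n-\frac2n\sum_i\frac{\sigma(u_i)}{z-u_i},\label{eq:Y}\\
H(z)=(z-x)\frac{Y(z)^2-z^2+4}{\sigma(z)},\qquad
B(z)=(z-x)\Big\{2j+\kappa(Y'(z)-1)+2\sum_l(Y[z,y_l]-1)\Big\}.\notag
\end{gather}
Since $0\le\sigma(u_i)\le C$, these random variables are bounded for each $z$. The function $Y$ is increasing and concave on $(x,\infty)$, and $\im Y(z)$ has the sign of $\im z$.

\begin{lemma}
For $\re z>x$ and every bounded smooth symmetric $F(u)$ with bounded gradient,
\begin{align}
\E\Big[H(z)-\frac2nB(z)\Big]&=\frac{4\sigma(x)}{\alpha n^2}\,p(x,y),\label{eq:loop1}\\
\E\Big[\Big(H'(z)-\frac2nB'(z)\Big)F\Big]&=-\frac4{\alpha n^2}\,\E\sum_i\frac{\sigma(u_i)(x-u_i)}{(z-u_i)^2}\,\partial_iF.\label{eq:loop2}
\end{align}
\end{lemma}

\begin{proof}
Let $\mu$ be the symmetrized density of $\E^{x,y}$ and $V_z(u)=(z-x)\sigma(u)/(z-u)$. We have $V_z[u,u']=(z-x)\sigma(z)/((z-u)(z-u'))$. Together with \eqref{eq:Pearson} this gives
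\[
\frac1\mu\sum_i\partial_i\big(V_z(u_i)\mu\big)=\alpha(z-x)\Big\{\sigma W^2-n(z+2\theta)W+nN+\kappa(\sigma W)'+2\sum_l(\sigma W)[z,y_l]\Big\}.
\]
Since $(z+2\theta)^2=z^2-4+4\sigma(z)$, the right side equals $\frac{\alpha n^2}4(H-\frac2nB)$. Now integrate by parts. The function $V_z(u_i)\mu$ is absolutely continuous in $u_i$, and $\sigma w$ vanishes at the left end of its support. As $V_z(x)=\sigma(x)$, the boundary terms at $x$ add up to $\sigma(x)p(x,y)$, which gives \eqref{eq:loop1}. For \eqref{eq:loop2} use $\partial_zV_z(u)=\sigma(u)(x-u)/(z-u)^2$ instead, which vanishes at $u=x$.
\end{proof}

\begin{lemma}\label{l:H'}
Let $\re z>x$, $r=|z-x|$ and $S(r)=|Y(x+r)|+|Y(x+2r)|$. Then
\[
\|H'(z)\|_{16}\le\frac{C}{nr}\|S(r)\|_{16}.
\]
\end{lemma}

\begin{proof}
For $u\le x$ we have $|z-u|^2\ge r^2+(x-u)^2\ge(x+r-u)^2/2$. By concavity of $Y$,
\[
1+\frac2n\sum_i\frac{\sigma(u_i)}{|z-u_i|^2}\le2Y'(x+r)\le8Y'(x+2r)\le\frac{8S}r.
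\]
Hence $|Y'(z)|\le8S/r$, and integrating along an arc gives $|Y(z)|\le CS$. Next,
\[
B'(z)=2j+\frac2n\sum_i\frac{\sigma(u_i)}{(z-u_i)^2}\Big\{\kappa\Big(1-2\frac{z-x}{z-u_i}\Big)+2\sum_l\frac{x-u_i}{y_l-u_i}\Big\}.
\]
So $|B'(z)|\le CS/r$, however close the $y_l$ are to $x$. From $\partial_iH=-\frac4n(z-x)Y(z)/(z-u_i)^2$ we get $|\partial_iH'|\le CS/(n|z-u_i|^2)$, and therefore
\[
\sum_i\frac{\sigma(u_i)(x-u_i)}{|z-u_i|^2}|\partial_iH'|\le\frac{CS^2}{r^2}.
\]
Taking $F=\overline{H'}|H'|^{14}$ in \eqref{eq:loop2} yields
\[
\E|H'|^{16}\le C\,\E\Big[\frac S{nr}|H'|^{15}\Big]+C\,\E\Big[\Big(\frac S{nr}\Big)^2|H'|^{14}\Big].
\]
The claim follows from H\"older's inequality.
\end{proof}

Let $f$ be as in \eqref{eq:f}, now for any $x\in(-2,3]$. For real $z>x$ put
\[
U(z)=H(z)-f(z)=\frac{(z-x)Y(z)^2}{\sigma(z)}.
\]
We record three facts. First, \eqref{eq:Y} gives $|Y(x+r)-r|\le C(1+1/r)$, so $Y>0$ on $[x+C_1,\infty)$ for a constant $C_1\ge4$. Second,
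\begin{equation}\label{eq:Upos}
U'(z)\ge\frac{\sigma(x)}{\sigma(z)^2}Y(z)^2\qquad\text{if }Y(z)\ge0.
\end{equation}
Third, $f'(z)=\sigma(x)(4-z^2)/\sigma(z)^2-2z(z-x)/\sigma(z)$, which is at most $-c(z-x)$ when $z\ge2$. Hence
\begin{equation}\label{eq:Uneg}
-U'(z)\le|H'(z)|-c(z-x)\le C\frac{H'(z)^2}{z-x}\qquad\text{if }z\ge2.
\end{equation}

\begin{lemma}\label{l:apriori}
Suppose that $|x-2|/8\le\ell\le1$ and that $n\ell^{3/2}$ exceeds a large constant. If $\re z>x$ and $r=|z-x|\ge\ell$, then
\[
\|Y(x+r)\|_{16}\le C\omega(r),\qquad\|H'(z)\|_{16}\le\frac{C\omega(r)}{nr}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{l:H'} it suffices to bound $\Lambda=\sup_{r\ge\ell}\|Y(x+r)\|_{16}/\omega(r)$. The deterministic bound on $Y$ shows that $\Lambda<\infty$ and takes care of $r\ge1/8$. So let $\ell\le r\le1/8$ and $z=x+r$. Then $x\ge1$, and $|f'(x+s)|\le Cs$ for $\ell\le s\le1$.

If $Y(z)\ge0$, then \eqref{eq:Upos} gives $Y(z)^2\le C(r+|H'(z)|)\le C(r+H'(z)^2/r)$.

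If $Y(z)<0$, then $Y$ has a zero $z_*\in(z,x+C_1)$, and $U(z)=-\int_z^{z_*}U'$. For $x+s\ge2$ we use \eqref{eq:Uneg}. If $x+s<2$, then $s\le8\ell$, and we use $|U'(x+s)|\le Cs+H'(x+s)^2/s$. This gives
\[
Y(z)^2\le\frac{CU(z)}r\le Cr+\frac Cr\int_r^{C_1}H'(x+s)^2\,\frac{ds}s .
\]

By Lemma \ref{l:H'}, $\|H'(x+s)\|_{16}\le C\Lambda/(n\sqrt s)$ for $\ell\le s\le C_1$. Adding the two bounds and taking $L^8$ norms, we get $\|Y(z)\|_{16}^2\le Cr+C\Lambda^2/(nr)^2$. Thus $\Lambda^2\le C+C\Lambda^2/(n^2\ell^3)$, and so $\Lambda\le C$.
\end{proof}

\subsection{The deterministic approximation}\label{s:det}
Let $-2<x<2$ and $\delta=2-x$. A maximizer $z_0$ in \eqref{eq:f} is a double zero of the monic cubic $\sigma(A-f)$. It is therefore unique, and
\begin{equation}\label{eq:cubic}
(z-x)(z^2-4)+A\sigma(z)=(z-z_0)^2(z-b),\qquad b=x-2z_0.
\end{equation}
The equation $f'(z_0)=0$ reads $\frac1{\delta-r_0}-\frac1{r_0}=\frac1{z_0+2}-\frac\theta{\sigma(z_0)}$. The right side lies between $0$ and $1/(z_0+2)\le1/r_0$. Consequently
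\begin{equation}\label{eq:r0}
\delta/2\le r_0\le2\delta/3,\qquad z_0\ge(x+2)/2,\qquad b\le-2,\qquad r_0=\delta/2+O(\delta^2).
\end{equation}
Since $z_0\ne b$, we have $f''(z_0)\neq0$, so $z_0$ depends smoothly on $x$. For $x\ge2$ we put $A=0$, $z_0=2$ and $b=-2$. In both cases let $\bar x=\min(x,2)$ and
\[
\Sigma(z)=\sqrt{z-\bar x}\,\sqrt{z-b},\qquad Y_0(z)=\frac{z-z_0}{z-\bar x}\Sigma(z),\qquad W_0=\frac{n(z+2\theta-Y_0)}{2\sigma},\qquad D=W-W_0.
\]
For $x<2$ we have $\Sigma(z_0)=\Sigma_0$. Since $(z-x)Y_0^2/\sigma=A-f$ and $Y-Y_0=-2\sigma D/n$,
\begin{equation}\label{eq:HA}
H-A=-\frac2n(z-x)(Y+Y_0)D=(z-x)\Big(-\frac4nY_0D+\frac4{n^2}\sigma D^2\Big).
\end{equation}
Also $Y_0(z)=z+O(1/z)$ at infinity, so Cauchy's formula gives
\[
Y_0(z)=z-\frac1\pi\int_b^{\bar x}(z_0-u)\sqrt{\frac{u-b}{\bar x-u}}\,\frac{du}{z-u}.
\]
It follows that
\begin{equation}\label{eq:ImY}
\frac{\im Y_0(z)}{\im z}\ge\frac{c\,\omega(r)}r\qquad\text{for nonreal $z$ with }\re z>x,\ r=|z-x|\ge|x-2|/8.
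\end{equation}
Indeed, the ratio is at least $1$, which suffices when $r\ge1/8$. When $r<1/8$, restrict the integral to $[\bar x-2r,\bar x-r]$, where the weight is at least $c\sqrt r$ and $|z-u|\le Cr$.

\subsection{The local law}
Let $0<d\le1$ and $h=1/(nd^{3/2})$. We call $(x,d)$ \emph{admissible} if $h$ is smaller than a small constant and one of the following holds:
\[
\text{(L)}\quad x=2-4d>-2;\qquad\qquad\text{(R)}\quad 2\le x\le2+d\sqrt h .
\]
In case (L), \eqref{eq:r0} gives $2d\le r_0\le8d/3$ and $x+d-b\ge1$.

\begin{proposition}\label{p:local}
If $(x,d)$ is admissible, then for all $y\in(x,\infty)^k$, all $r\ge d$ and $0\le i\le3$,
\[
\|D^{(i)}(x+r)\|_4\le Cr^{-1-i}.
\]
\end{proposition}

\begin{proof}
Lemma \ref{l:apriori} applies with $\ell=d/2$ in case (L). It applies with $\ell=d\sqrt h$ in case (R), where $n\ell^{3/2}=h^{-1/4}$. We first find a real point $z_1$ such that
\begin{equation}\label{eq:z1}
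\|H(z_1)-A\|_4\le C\sqrt d/n .
\end{equation}
In case (R) take $z_1=x+\ell$. Then $|H(z_1)|\le C\ell(Y(z_1)^2+\ell)$, which has norm at most $C\ell^2=C\sqrt d/n$.

In case (L) take $z_1=z_0$, so that $H(z_1)-A=U(z_0)\ge0$. Let $I=\int_{x+d}^2|H'|$, and note that $\|I\|_8\le C\sqrt d/n$. For $z\in[x+d,2]$,
\begin{equation}\label{eq:Ucomp}
U(z_0)-U(z)\le I-(A-f(z))\le I.
\end{equation}
There are three possibilities.
\begin{itemize}
\item If $Y$ vanishes somewhere in $[x+d,2]$, then $U(z_0)\le I$.
\item If $Y$ vanishes to the right of $2$, then \eqref{eq:Uneg} gives
\[
U(z_0)\le I+U(2)\le I+C\int_{4d}^{C_1}H'(x+s)^2\,\frac{ds}s.
\]
The last term has $L^4$ norm at most $C/(n^2d)\le C\sqrt d/n$.
\item Otherwise $Y>0$ on $[x+d,\infty)$, and $U(z_0)\ge U(x+d)$ by \eqref{eq:Upos}. Then \eqref{eq:Ucomp} and \eqref{eq:cubic} force $I\ge A-f(x+d)\ge cd^2$. Hence $U(z_0)\le CI\,U(z_0)/d^2$. Since $\|U(z_0)\|_8\le Cd^2$, this bound has $L^4$ norm at most $C\sqrt d/n$.
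\end{itemize}
This proves \eqref{eq:z1}.

Integrate $H'$ from $z_1$ along the real axis and then along an arc centred at $x$. We get $\|H(\zeta)-A\|_4\le C\omega(|\zeta-x|)/n$ whenever $\re\zeta>x$ and $|\zeta-x|\ge d/2$. The imaginary parts of $Y$ and $Y_0$ have the same sign, so $|Y+Y_0|\ge|\im Y_0|$. By \eqref{eq:HA} and \eqref{eq:ImY}, for such $\zeta$,
\[
\|D(\zeta)\|_4\le C/|\im\zeta|.
\]
Finally let $z=x+r$ with $r\ge d$. On the circle $|\zeta-z|=r/2$ we have $|1-4(\zeta-z)^2/r^2|=4|\im\zeta|/r$. Hence the analytic function $(1-4(\zeta-z)^2/r^2)D(\zeta)$ has $L^4$ norm at most $C/r$ on that circle. Cauchy's formula gives $\|D(\zeta)\|_4\le C/r$ for $|\zeta-z|\le r/4$, and then the bounds on the derivatives.
\end{proof}

\section{Moments of the characteristic polynomial}\label{s:mom}

Let $\cM(y)=\E_N[\Pi_y\mid u_1\le x]$. If $x<x'\le\min_l y_l$, then $\Pi_y$ and $\mathbf 1_{u_1\le x}$ are nonincreasing functions on $\{u_1\le x'\}$. By the FKG inequality, $\cM(y)$ is therefore nonincreasing in $x$. This has two consequences:
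\begin{equation}\label{eq:FKG}
0\le p(x,y)\le p_N(x),\qquad \P_N(u_1\le x)\,\cM(y)\le\E_N[\Pi_y;\,u_1\le\min_ly_l]\le\cM(y).
\end{equation}

Put $a=(\bar x-b)/4$, and for $z\ge\bar x$ define $\xi(z)\ge1$ by $z=\frac{\bar x+b}2+a(\xi+\xi^{-1})$. Then
\begin{equation}\label{eq:xi}
\Sigma=a(\xi-\xi^{-1}),\qquad\frac{\xi'}\xi=\frac1\Sigma,\qquad\frac{z-b}{z-\bar x}=\Big(\frac{\xi+1}{\xi-1}\Big)^2,\qquad\Sigma[z,y]-1=\frac2{\xi(z)\xi(y)-1}.
\end{equation}
Write $\xi_l=\xi(y_l)$ and $\xi_0=\xi(z_0)$. Since $W_0/n=1/z+O(z^{-2})$, it has a primitive $g$ with $g(z)=\log z+o(1)$ at infinity. Define
\[
G(y)=\prod_{l=1}^k(a\xi_l)^{-\beta j}\Big[\frac{\xi_l+1}{\xi_l-1}\Big(1-\frac1{\xi_l\xi_0}\Big)^2\Big]^{1-\alpha}\prod_{l,l'=1}^k\Big(1-\frac1{\xi_l\xi_{l'}}\Big)^{-\beta}.
\]

\begin{proposition}\label{p:mom}
Let $(x,d)$ be admissible and $y\in[x+d,\infty)^k$. Then
\[
\cM(y)=G(y)\exp\Big(\beta n\sum_lg(y_l)+O(h+h')\Big),
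\]
where $h'=0$ in case (L) and $h'=\min(1,hd\,p_N(x))$ in case (R).
\end{proposition}

\begin{proof}
Let $B_0$ be defined like $B$, with $Y_0$ in place of $Y$. Inserting \eqref{eq:HA} in \eqref{eq:loop1} gives the exact identity
\begin{equation}\label{eq:master}
\frac{\sigma(x)}\alpha p(x,y)=\frac{n^2A}4-n(z-x)Y_0(z)\,\E D(z)-\frac n2B_0(z)+R(z),
\end{equation}
where $R(z)=(z-x)\,\E\big[\sigma D^2+\kappa(\sigma D)'+2\sum_l(\sigma D)[z,y_l]\big]$.

Suppose that $z=x+r$ and all the $y_l$ are at least $x+s$, where $s\ge d$. Proposition \ref{p:local} and the bound $\sigma(x+r)\le C(1+r)$ give
\begin{equation}\label{eq:R}
|R(z)|\le\frac{Cr(1+s)}{s^2}\le\frac{Cr}{ds},\qquad\sup_{[x+d,x+4d]}|R^{(i)}|\le Cd^{-1-i}\quad(0\le i\le2).
\end{equation}
Note also that $\Sigma(z)\ge\sqrt r$. Define
\begin{equation}\label{eq:D1}
D_1(z)=-\frac j\Sigma-\frac\kappa2\Big\{\frac{\Sigma[z,z_0]-1}\Sigma+\frac1{2(z-b)}-\frac1{2(z-\bar x)}\Big\}-\sum_l\frac{\Sigma[z,y_l]-1}\Sigma .
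\end{equation}

In case (L) we have $(z-x)Y_0=(z-z_0)\Sigma$, and hence
\begin{gather*}
(z-x)Y_0'=\Sigma+\frac{(z-z_0)\Sigma}2\Big(\frac1{z-b}-\frac1{z-x}\Big),\\
(z-x)Y_0[z,y]=(z-z_0)\Sigma[z,y]+\Sigma(y)-Y_0(y).
\end{gather*}
These show that $B_0[z,z_0]=-2\Sigma D_1$. Subtracting from \eqref{eq:master} its value at $z_0$, we find
\begin{equation}\label{eq:ED}
\E D(z)-D_1(z)=\frac{R[z,z_0]}{n\Sigma(z)}=O\Big(\frac1{nds^{3/2}}\Big).
\end{equation}
Here we used the bound on $R'$ if $r\le4d$, and the inequality $z-z_0\ge r/3$ otherwise.

In case (R) we have $Y_0=\Sigma$ and $B_0=-2(z-x)\Sigma D_1$. So \eqref{eq:master} directly gives
\[
|\E D(z)-D_1(z)|\le\frac{C(1+d\,p(x,y))}{nds^{3/2}}.
\]
Evaluating \eqref{eq:master} at $z=x+d$ also gives $p(x,y)\le Cn\sqrt d$. Together with \eqref{eq:FKG}, this shows that $hd\,p(x,y)\le Ch'$.

Now $\partial_{y_l}\log\cM=\beta\,\E W(y_l)$, and \eqref{eq:xi} gives $\partial_{y_l}\log G=\beta D_1(y_l)$. Consider $\log\cM-\log G-\beta n\sum_l g(y_l)$ along the ray $y+v(1,\dots,1)$, $v\ge0$. It tends to $0$ as $v\to\infty$, because $\cM$ and $Ge^{\beta n\sum g}$ are both asymptotic to $v^{\beta kN}$. Its derivative is bounded by the estimates above with $s=d+v$. Integrating over $v$ gives $O(h+h')$.
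\end{proof}

Let $K=e^{-\alpha n}$ in the Hermite case and $K=e^{-\alpha(m+n)}$ in the Laguerre case. Define $c_n$, and the function $J_x$ on $(\bar x,\infty)$, by
\[
c_n=\frac{\Gamma(\alpha)}{2\pi}(\alpha n)^{1-\alpha},\qquad w(y)e^{\beta ng(y)}=K\sigma(y)^{\alpha-1}e^{-\beta nJ_x(y)}.
\]

\begin{lemma}\label{l:norm}
We have $Z_{N-1}/Z_N=c_nK^{-1}(1+O(1/n))$ and $J_x'=Y_0/(2\sigma)$. If $x\ge2$, then $J_x=J$. If $x<2$, then $J_x(z_0)=\Xi(x)-\Psi(x)$.
\end{lemma}

\begin{proof}
By \eqref{eq:Mehta} and \eqref{eq:Lag}, $Z_N/Z_{N-1}$ equals $\Gamma(\alpha N)/\Gamma(\alpha)$ times
\[
\sqrt{2\pi}\,(\alpha n)^{-1/2-\alpha(N-1)}\qquad\text{or}\qquad\theta^{-1-\beta(N-1)}(\alpha m)^{-\alpha(m+n-2j-1)}\Gamma(\alpha(m-j)),
\]
respectively. Stirling's formula gives the first claim, and \eqref{eq:Pearson} gives the second.

For $x\ge2$ we have $g'=1/(\xi+\theta)$, so
\[
g=\log\xi+\frac1{2\xi^2}\quad(\theta=0),\qquad g=\log(\xi+\theta)+\frac1{\theta\xi}-\frac{\log(1+\theta/\xi)}{\theta^2}\quad(\theta>0).
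\]
Setting $\xi=1$ gives $J_x(2)=0$, and hence $J_x=J$.

For $x<2$, differentiate $Y_0^2=z^2-4+A\sigma(z)/(z-x)$ in $x$. We have $A'=-A/r_0$ by \eqref{eq:f}, and $A\sigma(x)=r_0^2(x-b)$ by \eqref{eq:cubic}. Hence
\[
\frac{\partial_xY_0(z)}{2\sigma(z)}=-\frac A{4r_0(z-x)\Sigma(z)}=\frac{r_0}{2\sigma(x)}\,\partial_z\frac{\Sigma(z)}{z-x}.
\]
Since $J_x'(z_0)=0$,
\[
\frac d{dx}J_x(z_0)=-(\partial_xg)(z_0)=-\int_{z_0}^\infty\frac{\partial_xY_0}{2\sigma}\,dz=\frac{\Sigma_0-r_0}{2\sigma(x)}.
\]
Finally, $J_x(z_0)\to J(2)=0$ as $x\uparrow2$, which proves the last claim.
\end{proof}

For $j\ge k$ define
\[
\cK(y)=\frac{Z_N}{Z_{N+k}}\cM(y)\prod_lw(y_l),\qquad\phi(y)=c_n^k\,G(y)\prod_l\sigma(y_l)^{\alpha-1}.
\]
Under the assumptions of Proposition \ref{p:mom}, we have shown that
\begin{equation}\label{eq:K}
\cK(y)=\phi(y)\exp\Big(-\beta n\sum_lJ_x(y_l)+O(h+h')\Big).
\end{equation}

\section{Asymptotics of right tails}\label{s:right}

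For $x\ge2$ and $j=k$ we have $\xi(z)=(z+\sqrt{z^2-4})/2$ and
\begin{equation}\label{eq:phiR}
\phi(y)=c_n^k\prod_l\Big(\frac{\sigma(y_l)}{1-\xi_l^{-2}}\Big)^{\alpha-1}\xi_l^{-\beta k}\prod_{l,l'}\Big(1-\frac1{\xi_l\xi_{l'}}\Big)^{-\beta}.
\end{equation}
Taking $j>k$ only decreases $\phi$. For $s>2$ let $d=\min((s-2)/2,1)$, so that $h\asymp t^{-3/2}+n^{-1}$. With $\phi$ as in \eqref{eq:phiR}, put
\[
I_k(s)=\int_{y_1>\dots>y_k>s}\Delta(y)^\beta\phi(y)\,e^{-\beta n\sum_lJ(y_l)}\,dy.
\]

\begin{lemma}\label{l:laplace}
If $h$ is small enough, then
\[
I_k(s)=C^+_{\beta,k}\,\xi(s)^{(\alpha-1)k}\Big(\frac{\alpha n(s^2-4)^{3/2}}{\sigma(s)}\Big)^{-\alpha k^2}e^{-\beta knJ(s)}(1+O(h)).
\]
\end{lemma}

\begin{proof}
Let $L=\beta nJ'(s)=\alpha n\sqrt{s^2-4}/\sigma(s)$, so that $L(s-2)\ge c/h$. Substitute $y_l=s+v_l/L$. Since $0\le J''(y)/J'(y)\le1/(y-2)$,
\[
v_l\le\beta n(J(y_l)-J(s))\le v_l+Chv_l^2 .
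\]
By \eqref{eq:xi}, $|\partial_{y_l}\log\phi|\le C/(s-2)$ on $[s,\infty)^k$. Hence $\phi(y)=\phi(s,\dots,s)e^{O(h\sum v_l)}$, and
\[
I_k(s)=\phi(s,\dots,s)\,e^{-\beta knJ(s)}L^{-k-\alpha k(k-1)}(1+O(h))\int_{v_1>\dots>v_k>0}\Delta(v)^\beta e^{-\sum v_l}\,dv.
\]
It remains to insert \eqref{eq:Lag} with $c=1$, and the value
\[
\phi(s,\dots,s)=\Big(\frac{\Gamma(\alpha)}{2\pi}\Big)^k\Big(\frac{\xi(s)}L\Big)^{(\alpha-1)k}(s^2-4)^{-\alpha k^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:right}]
Under $\P_{N+k}$, the density of the top $k$ points at $y_1>\dots>y_k$ is
\[
\rho(y)=\frac{Z_N}{Z_{N+k}}\,\Delta(y)^\beta\,\E_N[\Pi_y;\,u_1\le y_k]\prod_lw(y_l).
\]
By \eqref{eq:FKG}, for any position $x<y_k$ of the wall,
\begin{equation}\label{eq:sandwich}
\P_N(u_1\le x)\,\Delta(y)^\beta\cK(y)\le\rho(y)\le\Delta(y)^\beta\cK(y).
\end{equation}

We first use the upper bound with a single point, with $j=k+1$, and with the wall at $x=2$. Since $h'\le1$, formula \eqref{eq:K} and Lemma \ref{l:laplace} give
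\begin{equation}\label{eq:crude}
\P_{n-k}(u_1>s')\le CI_1(s')\le Ce^{-cn(s'-2)^{3/2}}
\end{equation}
whenever $2<s'\le3$ and $n(s'-2)^{3/2}$ is large.

Now take $N=n-k$, let $d$ and $h$ be associated with $s$ as above, and put $\ell=d\sqrt h$. By \eqref{eq:crude},
\[
\P_N(u_1>2+\ell/2)\le Ce^{-ch^{-1/4}}\le Ch.
\]
The mean value theorem provides $x\in[2+\ell/2,2+\ell]$ with $p_N(x)\le Ch/\ell$. The pair $(x,d)$ is admissible, $x+d\le s$, and $h'\le Ch$. By \eqref{eq:sandwich} and \eqref{eq:K},
\[
\rho(y)=\Delta(y)^\beta\phi(y)e^{-\beta n\sum_lJ(y_l)}(1+O(h))\qquad\text{uniformly for }y_k\ge s.
\]
Thus $\P(u_k\ge s)=I_k(s)(1+O(h))$, and Lemma \ref{l:laplace} completes the proof.
\end{proof}

\section{Asymptotics of left tails}\label{s:left}

In this section $-2<x<2$, $\delta=2-x=4d$ and $t=(n/\sigma(2))^{2/3}\delta\ge t_0$. We are in case (L), and $h\asymp t^{-3/2}$. For $x\ge-1$ we have $\sigma(x)\ge3/4$. Then \eqref{eq:r0} gives $A=\delta^2e^{O(\delta)}/\sigma(2)$ and $\Sigma_0=\sqrt{2\delta}\,e^{O(\delta)}$, so
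\begin{equation}\label{eq:small}
n^2\Phi(x)=\frac{t^3}{24}e^{O(\delta)},\qquad n\Psi(x)=\frac{\sqrt2}3t^{3/2}e^{O(\delta)},\qquad n\Xi(x)=O(t^{3/2}\sqrt\delta).
\end{equation}

\subsection{The largest eigenvalue}
Here there are no points $y_l$. Put $e_1=1/(z_0-x)$ and $e_2=1/(z_0-b)$. At $z_0$ we have $1/\Sigma=\sqrt{e_1e_2}$, $\Sigma'/\Sigma=(e_1+e_2)/2$ and $\Sigma''/\Sigma=-(e_1-e_2)^2/4$. So \eqref{eq:D1} gives
\begin{equation}\label{eq:D1z0}
\begin{aligned}
D_1(z_0)&=-\frac\kappa2e_2+\Big(\frac\kappa2-j\Big)\sqrt{e_1e_2},\\
D_1'(z_0)&=-\frac\kappa{16}(e_1^2-2e_1e_2-7e_2^2)-\Big(\frac\kappa2-j\Big)\frac{e_1+e_2}2\sqrt{e_1e_2}.
\end{aligned}
\end{equation}
Define
\[
R_0=r_0\Big\{\sigma(z_0)\Big(D_1(z_0)^2+\kappa D_1'(z_0)+\frac{(e_1-e_2)^2}{16\alpha}\Big)+\kappa\theta D_1(z_0)\Big\}
\]
and
\[
\cE_N(x)=\log\P_N(u_1\le x)+\beta n^2\Phi(x)-\beta jn\,\Xi(x)-(\alpha-1)n\big(\Psi(x)-\Xi(x)\big).
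\]

\begin{lemma}\label{l:deriv}
Uniformly for $-2<x<2$ with $t\ge t_0$, we have $\sigma(x)\cE_N'(x)=\alpha R_0+O(h/d)$.
\end{lemma}

\begin{proof}
We have $Y_0(z_0)=0$ and $B_0(z_0)=2jr_0+\kappa(\Sigma_0-r_0)$. So \eqref{eq:master} at $z=z_0$ says exactly that $\sigma(x)\cE_N'(x)=\alpha R(z_0)$. By \eqref{eq:R} and the identity in \eqref{eq:ED},
\[
\E D(z_0)=D_1(z_0)+O(h/d),\qquad\E D'(z_0)=D_1'(z_0)+O(h/d^2).
\]
It remains to find the variance of $D(z_0)$. Apply \eqref{eq:loop2} at $z=z_0$ with $F=D(z_0)-\E D(z_0)$. By \eqref{eq:HA} and Proposition \ref{p:local}, the left side is $-\frac4n\Sigma_0\Var D(z_0)+O(n^{-2}d^{-3})$. By \eqref{eq:Y}, the right side is
\[
-\frac4{\alpha n^2}\E\sum_i\frac{\sigma(u_i)(x-u_i)}{(z_0-u_i)^4}=\frac1{3\alpha n}\E\big((z-x)Y\big)'''(z_0)=\frac{\Sigma''(z_0)}{\alpha n}+O(n^{-2}d^{-3}).
\]
Hence $\Var D(z_0)=(e_1-e_2)^2/(16\alpha)+O(h/d^2)$, and so $R(z_0)=R_0+O(h/d)$.
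\end{proof}

\begin{proposition}\label{p:left1}
For $-1\le x<2$ with $t\ge t_0$,
\[
\cE_N(x)=\frac\nu8\log t+\log\tau_\beta+O(t^{-3/2}+\sqrt\delta+\vep_n),
\]
where $\vep_n\to0$ does not depend on $x$ or $\theta$.
\end{proposition}

\begin{proof}
\emph{The case $\theta=1$, $j=0$.} Write $x=4v-2$ with $0<v<1$. Then $\sigma(z)=z+2$ and
\[
z_0=2v,\qquad b=-2,\qquad A=4(1-v)^2,\qquad e_1=\frac1{2(1-v)},\qquad e_2=\frac1{2(1+v)}=\frac1{\sigma(z_0)}.
\]
Consequently
\[
\beta\Phi=\alpha\Big(-\log v-\frac32+2v-\frac{v^2}2\Big),\qquad\Psi-\Xi=\int_v^1\frac{\sqrt{1-s^2}-1+s}s\,ds=\log2+O(v).
\]

We first evaluate $\cE_n$ at $v=n^{-3}$. The event $\{u_1\le x\}$ is $\{\lambda_1\le4nv\}$, and on it $e^{-\alpha\sum\lambda_i}=1+O(1/n)$. Let $\cG(n)=\sum_{i=0}^{n-1}\log\Gamma(1+i\alpha)$. By \eqref{eq:Lag} and \eqref{eq:Sel} with $c=\alpha$,
\[
\log\P_n(u_1\le x)=\alpha n^2\log(4\alpha nv)+2\cG(n)-\cG(2n)+O(1/n).
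\]
Recall that $\sum_{i<n}i\log i=(\frac{n^2-n}2+\frac1{12})\log n-\frac{n^2}4+\frac1{12}-\zeta'(-1)+o(1)$. Summing the definition of $\eta(i\alpha)$ over $1\le i<n$ therefore gives, for some constant $c_\alpha$,
\[
\cG(n)=\frac\alpha2n^2\log(\alpha n)-\frac{3\alpha}4n^2+\frac{1-\alpha}2n\log n+c_\alpha n+\frac\nu{12}\log n+\chi+o(1).
\]
All terms of order at least $n$ cancel in $\cE_n$, and we are left with
\begin{equation}\label{eq:start}
\cE_n(4n^{-3}-2)=\frac\nu{12}\log\frac n2+\chi+o(1).
\end{equation}

Next, \eqref{eq:D1z0} gives
\begin{align*}
\alpha R_0&=\frac{(e_1-e_2)^2}{16e_1e_2}+\alpha\kappa^2\Big(\frac{-e_1^2+6e_1e_2+3e_2^2}{16e_1e_2}-\frac{e_1+e_2}{4\sqrt{e_1e_2}}\Big)\\
&=\frac{v^2}{4(1-v^2)}+(\nu+1)\Big(\frac12-\frac1{2\sqrt{1-v^2}}-\frac v{8(1-v)}-\frac{3v}{8(1+v)}\Big).
\end{align*}
Here $dx/\sigma(x)=dv/v$. The primitive of $\alpha R_0/v$ that vanishes at $v=0$ is
\[
-\frac18\log(1-v^2)+(\nu+1)\Big(\frac12\log\frac{1+\sqrt{1-v^2}}2+\frac18\log(1-v)-\frac38\log(1+v)\Big),
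\]
which equals $\frac\nu8\log(1-v)-(1+\frac{7\nu}8)\log2+O(\sqrt\delta)$. The error in Lemma \ref{l:deriv} contributes at most
\[
C\int_{n^{-3}}^v\frac{ds}{ns(1-s)^{5/2}}=O\Big(t^{-3/2}+\frac{\log n}n\Big).
\]
Now add \eqref{eq:start} and use $1-v=t(2n)^{-2/3}$. The constant term is $\chi-(\frac\nu6+1+\frac{7\nu}8)\log2=\log\tau_\beta$, as required.

\emph{The general case.} Let $\widetilde\cE_N=\cE_N-\frac\nu8\log t$. For $x\ge-1$, \eqref{eq:D1z0} and \eqref{eq:r0} give
\[
\frac{\alpha R_0}{\sigma(x)}=\frac{1-\alpha\kappa^2}{16r_0}+O(\delta^{-1/2})=-\frac\nu{8\delta}+O(\delta^{-1/2}).
\]
By Lemma \ref{l:deriv}, $\widetilde\cE_N'=O(\delta^{-1/2}+n^{-1}\delta^{-5/2})$. Fix $T\ge t_0$ such that $TW_\beta^{(1)}$ has no atom at $-T$, and let $x_T$ be the point where $t=T$. For large $n$,
\begin{equation}\label{eq:osc}
|\widetilde\cE_N(x)-\widetilde\cE_N(x_T)|\le C\big(t^{-3/2}+\sqrt\delta+T^{-3/2}+\sqrt{2-x_T}\big).
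\end{equation}
By \eqref{eq:RRV} and \eqref{eq:small}, $\widetilde\cE_N(x_T)$ converges as $n\to\infty$ to a limit that does not depend on $\theta$ or $j$. The convergence is uniform in $\theta$, because \eqref{eq:RRV} holds along every sequence $m(n)$. By the first case, the limit is $\log\tau_\beta+O(T^{-3/2})$. Letting $T\to\infty$ sufficiently slowly with $n$ in \eqref{eq:osc} completes the proof.
\end{proof}

\subsection{The other edge eigenvalues}

\begin{lemma}\label{l:ratio}
For $k\ge1$ and $-1\le x<2$ with $t\ge t_0$,
\[
\frac{\P_n(u_{k+1}\le x<u_k)}{\P_{n-k}(u_1\le x)}=\frac{\prod_{i=1}^k\Gamma(i\alpha)}{(2\pi)^{k/2}}\,(2^{5/2}\beta t^{3/2})^{-g_{k+1}/2}\,e^{\beta kn(\Psi(x)-\Xi(x))+O(h+\sqrt\delta)}.
\]
\end{lemma}

\begin{proof}
Take $j=k$. The left side equals $\frac1{k!}\int_{(x,\infty)^k}|\Delta(y)|^\beta\cK(y)\,dy$, and \eqref{eq:K} describes $\cK$ on $[x+d,\infty)^k$.

Use the variables $v_l=(y_l-z_0)/d$. In these variables $\log\phi$ has bounded first and second derivatives on $\{y_l\ge x+d\text{ for all }l\}$, by \eqref{eq:xi}. Since $J_x'=Y_0/(2\sigma)$, the function $hn(J_x(z_0+dv)-J_x(z_0))$ has bounded derivatives up to order four on $|v|\le1$. It is at least $c\min(v^2,|v|)$ whenever $z_0+dv\ge x+d$. Hence
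\begin{equation}\label{eq:dom}
\cK(y)\le C\,\cK(z_0,\dots,z_0)\exp\Big(-\frac ch\sum_l\min(v_l^2,|v_l|)\Big)
\end{equation}
on $[x+d,\infty)^k$.

To extend this bound up to the wall, note that \eqref{eq:Pearson} and \eqref{eq:Y} give
\[
\sigma(y_l)\,\partial_{y_l}\log\cK(y)=-\alpha n\,\E Y(y_l)+(\alpha-1)\theta .
\]
Proposition \ref{p:local} holds for all $y\in(x,\infty)^k$. So if $y_l\le x+d$, then
\[
\E Y(y_l)\le\E Y(x+d)=Y_0(x+d)+O(1/(nd))\le-c\sqrt d.
\]
Thus $\cK$ increases in $y_l$ on $(x,x+d]$, where $-8/3\le v_l\le-1$. It follows that \eqref{eq:dom} holds on all of $(x,\infty)^k$, with a smaller $c$.

Laplace's method now applies at $(z_0,\dots,z_0)$, with
\[
L=\beta nJ_x''(z_0)=\frac{\alpha n\Sigma_0}{r_0\sigma(z_0)}\asymp\frac1{hd^2}.
\]
The corrections of order $\sqrt h$ are odd under $v\mapsto-v$ and integrate to zero. By \eqref{eq:Mehta} and Lemma \ref{l:norm}, the left side of the lemma equals
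\[
\phi(z_0,\dots,z_0)\,e^{\beta kn(\Psi-\Xi)}\,L^{-(1-\alpha)k/2-\alpha k^2/2}\,(2\pi)^{k/2}\prod_{i=1}^k\frac{\Gamma(i\alpha)}{\Gamma(\alpha)}\,(1+O(h)).
\]
Write $\simeq$ for equality up to a factor $e^{O(\sqrt\delta)}$. Since $a=z_0/2$ and $r_0=a(\xi_0-1)^2/\xi_0$, we have $a\simeq\xi_0\simeq1$ and $\xi_0-1\simeq\sqrt{r_0}$. Therefore
\[
L\simeq\frac{2\alpha n}{\sigma(2)\sqrt{r_0}},\qquad\phi(z_0,\dots,z_0)\simeq\Big(\frac{\Gamma(\alpha)}{2\pi}\Big)^k\Big(\frac{8\alpha n\sqrt{r_0}}{\sigma(2)}\Big)^{(1-\alpha)k}(4r_0)^{-\alpha k^2}.
\]
Finally,
\[
\frac1L\Big(\frac{8\alpha n\sqrt{r_0}}{\sigma(2)}\Big)^2\simeq(4r_0)^2L\simeq\frac{32\alpha nr_0^{3/2}}{\sigma(2)}\simeq2^{5/2}\beta t^{3/2},
\]
and $\alpha k^2+(\alpha-1)k=g_{k+1}$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:left}]
For $k=1$ the theorem is Proposition \ref{p:left1} with $j=0$. For $k\ge2$, combine Lemma \ref{l:ratio} for $k-1$ with Proposition \ref{p:left1} for $j=k-1$. The terms $\pm\beta(k-1)n\Xi$ cancel, and we obtain the stated formula for the probability that exactly $k-1$ points exceed $x$. By the same formula and \eqref{eq:small}, the probability that fewer points exceed $x$ is smaller by a factor $O(t^Ce^{-ct^{3/2}})$.
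\end{proof}

\begin{proof}[Proof of Theorems \ref{t:mod} and \ref{t:TW}]
In the notation of Theorem \ref{t:right}, for $2<s\le3$,
\[
nJ(s)=\frac23t^{3/2}e^{O(s-2)},\qquad\frac{\alpha n(s^2-4)^{3/2}}{\sigma(s)}=4\beta t^{3/2}e^{O(s-2)}.
\]
Insert these estimates in Theorem \ref{t:right}, and insert \eqref{eq:small} in Theorem \ref{t:left}. Taking $\gamma$ small and $t_1$ large gives Theorem \ref{t:mod}. Fixing $t$ and letting $n\to\infty$ in \eqref{eq:RRV} gives Theorem \ref{t:TW} at continuity points of the limiting distribution function. The remaining values of $t$ follow by monotonicity.
\end{proof}

\end{document}
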